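# COCYCLE SUPERRIGIDITY FOR HOMOGENEOUS ACTIONS OF HIGHER RANK GROUPS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a higher rank semisimple Lie group $G$ normally generates a simply connected Lie group $L$ with $H^2(\mathfrak l,\mathbb R)=0$, then over any probability preserving action of $L$, every $G$-cocycle with values in a Polish group of finite type extends to $L$. This classifies such cocycles for the corresponding homogeneous actions of $G$ and of its lattices, including those of $SL_3(\mathbb R)$. The main step shows that property (T) forces stable holonomies to exist for cocycles that are only measurable.

## 1. Introduction

Let a locally compact second countable group $G$ act nonsingularly on a standard measure space $(X,\mu)$, and let $\Lambda$ be a Polish group. A *cocycle* is a Borel map $c:G\times X\to\Lambda$ satisfying $c(gh,x)=c(g,hx)c(h,x)$ a.e. It is *cohomologous* to the cocycles $f(gx)c(g,x)f(x)^{-1}$, with $f:X\to\Lambda$ measurable. The group $\Lambda$ is of *finite type* if it is a closed subgroup of the unitary group of a separable tracial von Neumann algebra $(N,\tau)$. Countable groups and compact metrizable groups are examples. The action is *$\mathcal U_{\rm fin}$-cocycle superrigid* if every cocycle into a group of finite type is cohomologous to a homomorphism.

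Zimmer's theorem ([Z]) treats arbitrary ergodic actions of higher rank groups, but needs a linear algebraic target. Popa's theorem ([Po]), preceded by the scalar case in [PS], allows all targets of finite type, but concerns malleable actions such as Bernoulli shifts. It is natural to ask whether the basic examples of Zimmer's theory, the homogeneous actions, admit a classification of cocycles as strong as Popa's.

Several cases are known. Furman treated cocycles of finite covolume, such as those coming from orbit equivalences ([F1], [F2]). Translation actions of dense subgroups, with countable targets, are studied in [I], [GIT], [DV]. Witte Morris and Zimmer treated smooth compact principal bundles with an invariant connection ([WZ]). For general targets of finite type, Popa and Vaes classified the cocycles of $SL_n(\mathbb Z)\curvearrowright\mathbb T^n$ when $n\ge5$ ([PV]). Their proof, like Popa's, uses a deformation commuting with the action. To our knowledge the question was open for $SL_3(\mathbb Z)\curvearrowright \mathbb T^3$, and for a lattice of $SL_3(\mathbb R)$ acting on the quotient by another lattice.

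We answer it by an extension theorem that needs neither homogeneity nor ergodicity. Say that $G$ has *higher rank* if it is a connected semisimple Lie group all of whose simple factors have real rank at least two.

**Theorem.** *Let $G$ have higher rank and let $\iota:G\to L$ be a continuous homomorphism into a simply connected Lie group. Assume that*

(N) *the ideal of $\mathfrak l$ generated by $d\iota(\mathfrak g)$ is $\mathfrak l$;*

(H) *$H^2(\mathfrak l,\mathbb R)=0$.*

*Then for every probability preserving action $L\curvearrowright X$, every cocycle $G\times X\to\Lambda$ into a group of finite type is the restriction of a unique cocycle $L\times X\to\Lambda$.*

**Corollary.** *If $\Gamma,\Delta$ are lattices in a simply connected simple Lie group $G$ of real rank at least two, the left-right action $\Gamma\times\Delta\curvearrowright G$ is $\mathcal U_{\rm fin}$-cocycle superrigid. So is $SL_n(\mathbb Z)\ltimes\mathbb Z^n\curvearrowright\mathbb R^n$ for every $n\ge3$.*

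Condition (H) can always be arranged by passing to a central extension, and it cannot be dropped (see 3.7).

As in [PS] and [Po], property (T) is used to show that a deformation converges uniformly. Here the deformation is translation by small elements of $L$. It does not commute with $G$, but $G$ changes its scale only by bounded factors, and we show that this suffices. The resulting Theorem 3.1 holds for all Kazhdan groups. The holonomies it provides are then assembled by crossing Weyl chamber walls, in the manner of the theory of Hölder cocycles over higher rank abelian actions ([KS], [DK], [VW]).

## 2. Preliminaries

In this section $G$ is a locally compact second countable group with property (T), $L$ is a unimodular second countable Lie group, and $\iota:G\to L$ is a continuous homomorphism. The group $L$ acts on a probability space $(X,\mu)$ preserving $\mu$, and $c:G\times X\to\Lambda\subset\mathcal U(N)$ is a cocycle. We omit $\iota$ from the notation and write ${}^g\ell=g\ell g^{-1}$. Put $M=L^\infty(X)\overline\otimes N$, with its trace $\tau$. The map $g\mapsto c(g,\cdot)\in M$ is continuous for $\|\cdot\|_2$ ([M, III]).

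**2.1. Notation.** Fix a compact symmetric neighborhood $Q$ of $e$ that generates $G$, and let $|g|$ be the least $n\ge1$ with $g\in Q^n$. Fix a Euclidean norm on $\mathfrak l$ and put $B_r=\exp\{\|v\|\le r\}$. The letter $C$ denotes constants depending only on these data. For compact neighborhoods $B,B'$ of $e$ in $L$, set
$$\gamma(B',B)=1-\frac{|\{t\in L: B't\subset B\}|}{|B|},$$
where $|\cdot|$ is Haar measure. There is $r_*>0$ such that $B_{r'}B_{r-2r'}\subset B_r$ whenever $2r'\le r\le r_*$. Since $\gamma$ is invariant under conjugation, it follows that for $r'\le r\le r_*$,
$$\gamma({}^gB_{r'},{}^hB_r)\le C\,\|\mathrm{Ad}(h^{-1}g)\|\,r'/r. \tag{2.1}$$

**2.2. Definition.** Let $\mathcal M=M\overline\otimes\mathcal B(L^2(L))$, with its trace $\mathrm{Tr}$. Elements of $L^2(\mathcal M)$ are kernels $\zeta(x;\ell,\ell')$ with values in $L^2(N)$. The algebra $\mathcal M$ contains the left translations $\lambda_u$, $u\in L$, the projections $P_B$ of multiplication by $1_B(\ell)$, and, for $f\in M$, the operators $\pi(f)$ of multiplication by $f(\ell x)$. The formulas
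$$(\beta_t\zeta)(x;\ell,\ell')=\zeta(t^{-1}x;\ell t,\ell't),$$
$$(\alpha_g\zeta)(gx;{}^g\ell,{}^g\ell')=c(g,\ell x)\,\zeta(x;\ell,\ell')\,c(g,\ell'x)^*$$
define continuous trace preserving actions $\beta$ of $L$ and $\alpha$ of $G$ on $\mathcal M$. The action $\beta$ fixes $\pi(f)$ and $\lambda_u$, and
$$\beta_t(P_B)=P_{Bt^{-1}},\qquad\alpha_g(P_B)=P_{{}^gB},\qquad\alpha_g\beta_t=\beta_{{}^gt}\alpha_g.$$

Let $\mathcal S=\{K\in L^1(\mathcal M)_+:\mathrm{Tr}K\le1\}$, with the Hellinger distance $d(K,K')=\|K^{1/2}-K'^{1/2}\|_2$. By the Powers–Størmer and Cauchy–Schwarz inequalities,
$$d(K,K')^2\le\|K-K'\|_1\le2\,d(K,K').$$
We define
$$\Phi_B(K)=\frac1{|B|}\int_LP_B\,\beta_t(K)\,P_B\,dt,\qquad d_B(K,K')=d(\Phi_BK,\Phi_BK'),$$
and write $d_r$ for $d_{B_r}$. Since $\int P_{Bt}\,dt=|B|\cdot1$, the map $\Phi_B$ is the predual of a normal unital completely positive map.

For $u\in L$, define $k_u(K)\in L^1(M)$ by $\tau(f\,k_u(K))=\mathrm{Tr}(\pi(f)\lambda_u^*K)$ for $f\in M$. In terms of kernels, $k_u(K)(x)=\int K(\ell^{-1}x;u\ell,\ell)\,d\ell$. Thus $\|k_u(K)\|_1\le\|K\|_1$ and
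$$k_{{}^gu}(\alpha_gK)(gx)=c(g,ux)\,k_u(K)(x)\,c(g,x)^*. \tag{2.2}$$
Finally, let $E_B\in\mathcal S$ be the projection with kernel $|B|^{-1}1_B(\ell)1_B(\ell')$, and put $E=E_{B_{r_*}}$.

**2.3. Lemma.** *Let $K,K'\in\mathcal S$ and $\gamma=\gamma(B',B)$.*

1° *We have $d_B(K,K')\le d(K,K')$ and $\alpha_g\Phi_B=\Phi_{{}^gB}\alpha_g$. In particular, $d_{{}^gB}(\alpha_gK,\alpha_gK')=d_B(K,K')$.*

2° *We have $d(\Phi_{B'}\Phi_BK,\Phi_{B'}K)\le\sqrt{2\gamma}$ and $d_{B'}(K,K')\le d_B(K,K')+3\sqrt\gamma$.*

3° *If $u\in B_{r'}$ and $r'\le r\le r_*$, then*
$$\|k_u(K)-k_u(K')\|_1\le2d_r(K,K')+Cr'/r,\qquad\|k_u(E)-1\|_1\le Cr'/r_*.$$

4° *As $r\to0$, $\sup_{g\in Q}d_r(E,\alpha_gE)\to0$.*

*Proof.* 1°. The quantity $\mathrm{Tr}(K^{1/2}K'^{1/2})$ does not decrease under preduals of normal unital completely positive maps ([U], [Pe]), while traces are preserved. This gives the inequality. The identities follow from the relations in 2.2.

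2°. A change of variables gives
$$\Phi_{B'}\Phi_BK=\frac1{|B|}\int P_{Bs^{-1}}\,\Phi_{B'}(K)\,P_{Bs^{-1}}\,ds.$$
The integrand is positive, and it equals $\Phi_{B'}K$ when $B's\subset B$. Hence $\Phi_{B'}\Phi_BK\ge(1-\gamma)\Phi_{B'}K$. As $\Phi_{B'}\Phi_BK$ and $\Phi_{B'}K$ have the same trace, they differ by at most $2\gamma$ in $L^1$. This proves the first inequality. The second follows from it and 1°.

3°. The operator $y=\pi(f)\lambda_u^*$ is fixed by $\beta$, and $P_ByP_B=P_{B\cap u^{-1}B}\,y$. Therefore $k_u(\Phi_BK)=\kappa\,k_u(K)$ with $\kappa=|B\cap u^{-1}B|/|B|$. Also $k_u(E_B)=\kappa1$. For $B=B_r$ we have $\kappa\ge1-Cr'/r$ by (2.1), and both estimates follow.

4°. The argument of 2° gives $\Phi_{B'}E_B\ge(1-\gamma)E_{B'}$. So, up to $O(r)$ in $L^1$ and uniformly for $g\in Q$, we may replace $\Phi_{B_r}E$ by $E_{B_r}$, and $\Phi_{B_r}\alpha_gE$ by $\pi(c_g)E_{B_r}\pi(c_g)^*$, where $c_g(x)=c(g,g^{-1}x)$. These two projections are at distance at most
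$$\sup_{\ell,\ell'\in B_r}\|c_g(\ell\,\cdot)-c_g(\ell'\,\cdot)\|_2.$$
This tends to $0$ uniformly on $Q$, since $\{c_g:g\in Q\}$ is compact in $L^2(M)$. $\square$

Property (T) enters only through the next lemma, an approximate form of the fixed point property. Limiting arguments of this kind go back to [FM], among others.

**2.4. Lemma.** *There is an integer $m\ge2$ with the following property. Let $g\mapsto\xi_g$ be a continuous map from $G$ to a Hilbert space, let $\psi(g,h)=\|\xi_g-\xi_h\|^2$, and let $\delta>0$. Assume that*

(a) *$\|\xi_g-\xi_e\|\le2|g|\delta$ for $g\in Q^m$;*

(b) *$\iint_{Q^m\times Q^m}|\psi(sg,sh)-\psi(g,h)|\,dg\,dh\le\delta^2/m$ for $s\in Q^m$.*

*Then there is a probability density $p\le m$, supported in $Q^m$, such that*
$$\Big\|\int(\xi_{sg}-\xi_g)\,p(g)\,dg\Big\|\le\delta/8\quad\text{for all }s\in Q.$$

*Proof.* Suppose that for every $m$ there is a counterexample $\xi^{(m)}$, rescaled so that $\delta=1$. By (a), a subsequence of the kernels $\psi_m$ converges weak* in $L^\infty$, on each compact set, to a locally bounded kernel $\psi$. For real $f\in C_c(G)$ with $\int f=0$, put
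$$\|f\|^2=-\frac12\iint\psi(g,h)f(g)f(h)\,dg\,dh=\lim_m\Big\|\int f(g)\xi^{(m)}_g\,dg\Big\|^2.$$
This is a Hilbertian seminorm, and by (b) it is invariant under left translations.

Thus $G$ acts continuously by affine isometries on the separated completion of $\{f\in C_c(G):\int f=1\}$. By Delorme's theorem ([BHV, 2.12.4]) there is a fixed point. Its nearest point in the closure of the invariant convex set of probability densities is also fixed. Hence some density $p\in C_c(G)$ satisfies $\|sp-p\|\le1/10$ for all $s\in G$.

The functions $(sp-p)\otimes(sp-p)$, $s\in Q$, form a compact subset of $L^1$ with a common compact support. The limit above is therefore uniform on them. So $p$ satisfies the conclusion for some large $m$, a contradiction. $\square$

## 3. The main result

We keep the setting of Section 2. For $a\in G$, let $\mathfrak u(a)=\{v\in\mathfrak l:\mathrm{Ad}(a)^nv\to0\}$.

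**3.1. Theorem.** *For every $a\in G$,*
$$\sup_{n\ge0}\|c(a^n,e^v\,\cdot)-c(a^n,\cdot)\|_2\longrightarrow0\quad\text{as }v\to0\text{ in }\mathfrak u(a).$$
*Consequently, for every $u\in\exp\mathfrak u(a)$, the maps $x\mapsto c(a^n,ux)^{-1}c(a^n,x)$ converge in $\|\cdot\|_2$ as $n\to\infty$.*

Put $\mathrm{osc}(K,r)=\sup_{g\in Q}d_r(K,\alpha_gK)$. By 2.3.4°, $\mathrm{osc}(E,r)$ tends to $0$, but possibly very slowly. The next lemma produces nearby elements of $\mathcal S$ for which the decay is fast.

**3.2. Lemma.** *There are constants $A\ge1$ and $0<\delta_*<1/2$ with the following property. If $K\in\mathcal S$, $r\le r_*$, $0<\delta\le\delta_*$ and $\mathrm{osc}(K,r)\le\delta$, then there are $K'\in\mathcal S$ and $r'\in[\delta^Ar,r]$ such that*
$$\mathrm{osc}(K',r')\le\delta/2,\qquad d_{r'}(K,K')\le A\delta.$$

*Proof.* Let $m$ be given by Lemma 2.4. Write $K_g=\alpha_gK$, $D_j=B_{\delta^{4j}r}$ and $\psi_B(g,h)=d_B(K_g,K_h)^2$. By (2.1) and 2.3.2°,
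$$d_{{}^sD_{j'}}\le d_{{}^{s'}D_j}+C\delta^2\qquad(j'>j\ge0,\ s,s'\in Q^{2m}). \tag{3.1}$$
Write $g\in Q^m$ as a product of $|g|$ elements of $Q$ and use 2.3.1° and (3.1). For $\delta_*$ small this gives
$$d_{{}^sD_j}(K,K_g)\le|g|(\delta+C\delta^2)\le2|g|\delta\qquad(j\ge1,\ s,g\in Q^m). \tag{3.2}$$
Squaring (3.1), we obtain on $Q^m\times Q^m$, for $j\ge1$ and $s\in Q^m$,
$$\psi_{D_{j+2}}-C\delta^3\le\psi_{{}^sD_{j+1}}\le\psi_{D_j}+C\delta^3.$$

The integrals $I_j=\iint_{Q^m\times Q^m}\psi_{D_j}$, $j\ge1$, lie in $[0,C\delta^2]$. Given $n$, there is thus an odd $j<2n$ with $I_j-I_{j+2}\le C\delta^2/n$. Fix $n$ large, and then $\delta_*$ small. For this $j$ and $D=D_{j+1}$, we get
$$\iint_{Q^m\times Q^m}|\psi_{D_j}-\psi_{{}^sD}|\le\frac{\delta^2}{200m^2}\qquad(s\in Q^m). \tag{3.3}$$
Since $\psi_D(sg,sh)=\psi_{{}^{s^{-1}}D}(g,h)$, (3.2) and (3.3) show that Lemma 2.4 applies to $\xi_g=(\Phi_DK_g)^{1/2}$. Let $p$ be the resulting density, and put
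$$\zeta_B=\int(\Phi_BK_g)^{1/2}p(g)\,dg,\qquad V_B=\frac12\iint\psi_B(g,h)p(g)p(h)\,dg\,dh.$$
For any $K''\in\mathcal S$ we have the variance identity
$$\int d(K'',\Phi_BK_g)^2p(g)\,dg=V_B+\|K''^{1/2}-\zeta_B\|_2^2. \tag{3.4}$$

Define $K'=\zeta_{D_j}^2\in\mathcal S$. Let $s\in Q$ and $B={}^{s^{-1}}D$. By 2.3.1° and 2.3.2°,
$$d(\Phi_BK',\Phi_BK_g)\le d(\Phi_BK',\Phi_B\Phi_{D_j}K_g)+C\delta^2\le d(K',\Phi_{D_j}K_g)+C\delta^2.$$
Square, integrate against $p$, and apply (3.4) to both sides. Using (3.3) and $p\le m$, and decreasing $\delta_*$ if necessary, we find
$$\|(\Phi_BK')^{1/2}-\zeta_B\|_2^2\le V_{D_j}-V_B+C\delta^3\le\delta^2/64.$$
Applying $\alpha_s$ turns this into
$$\Big\|(\Phi_D\alpha_sK')^{1/2}-\int\xi_{sg}\,p(g)\,dg\Big\|_2\le\delta/8\qquad(s\in Q).$$
Comparing with the case $s=e$ and using the choice of $p$, we get $d_D(K',\alpha_sK')\le3\delta/8$. The case $s=e$ and (3.2) also give $d_D(K,K')\le\delta/8+2m\delta$. Take $r'=\delta^{4(j+1)}r$ and $A=8n+2m+1$. $\square$

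*Proof of Theorem 3.1.* We may choose $Q$ to contain $a$, and the norm on $\mathfrak l$ so that $\mathrm{Ad}(a)$ is a strict contraction on $\mathfrak u(a)$. Constants may now depend on $a$.

Fix $\delta\le\delta_*$ and put $\delta_i=2^{-i}\delta$. Start with $K_0=E$ and with $r_0\le r_*$ such that $\mathrm{osc}(E,r_0)\le\delta$. Lemma 3.2 gives $K_i\in\mathcal S$ and radii $r_i$ with
$$\mathrm{osc}(K_i,r_i)\le\delta_i,\qquad d_{r_{i+1}}(K_i,K_{i+1})\le A\delta_i,\qquad\delta_i^Ar_i\le r_{i+1}\le r_i.$$
Put $\rho_i=\delta_ir_i$. By 2.3.3°,
$$\|k_u(\alpha_aK_i)-k_u(K_i)\|_1\le C\delta_i\qquad(u\in B_{\rho_i}), \tag{3.5}$$
$$\|k_u(K_{i+1})-k_u(K_i)\|_1\le C\delta_i\qquad(u\in B_{\rho_{i+1}}). \tag{3.6}$$
Summing (3.6) and using 2.3.3° once more,
$$\|k_u(K_i)-1\|_1\le C\delta\qquad(u\in B_{\rho_i}). \tag{3.7}$$

Let $v\in\mathfrak u(a)$ with $0<\|v\|\le\rho_0$. Put $u=e^v$ and $u_n=a^nua^{-n}$. Let $i(n)$ be the largest $i$ with $\|\mathrm{Ad}(a)^nv\|\le\rho_i$. This sequence is nondecreasing. Since $\rho_{i+1}/\rho_i\ge\delta_i^A/2$, it takes the value $i$ at most $C\log(1/\delta_i)$ times. Define
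$$y_n(x)=c(a^n,ux)^*\;k_{u_n}(K_{i(n)})(a^nx)\;c(a^n,x).$$
By the cocycle identity, (2.2), (3.5) and (3.6),
$$\|y_{n+1}-y_n\|_1=\|k_{u_{n+1}}(K_{i(n+1)})-k_{u_{n+1}}(\alpha_aK_{i(n)})\|_1\le C\delta_{i(n)}.$$
The sum of these bounds is at most $C\sum_i\delta_i\log(1/\delta_i)\le C\delta\log(1/\delta)$.

Write $\phi_n(x)=c(a^n,ux)^*c(a^n,x)$. By (3.7), $\|y_n-\phi_n\|_1\le C\delta$, and $\phi_0=1$. Therefore, for all $n$,
$$\|\phi_n-1\|_2^2\le2\|\phi_n-1\|_1\le C\delta\log(1/\delta).$$
As $\delta$ was arbitrary, this proves the first assertion.

For any $u\in\exp\mathfrak u(a)$, the cocycle identity gives
$$\|\phi_{n+k}-\phi_n\|_2=\|c(a^k,u_n\,\cdot)-c(a^k,\cdot)\|_2.$$
So $(\phi_n)$ is Cauchy by the first assertion. $\square$

We can now prove the theorem of the introduction.

**3.3. Theorem.** *Let $G$ have higher rank, let $L$ be simply connected, and let $\iota:G\to L$ satisfy* (N) *and* (H). *Over any probability preserving action of $L$, every $G$-cocycle $c$ with values in a group $\Lambda$ of finite type extends uniquely to $L$.*

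*Proof.* The group $G$ has property (T) ([BHV, 3.5.4]). Let $\mathfrak a=\bigoplus\mathfrak a_i$ be a maximal split abelian subalgebra of $\mathfrak g$, decomposed along the simple factors, and let $\mathfrak l=\bigoplus\mathfrak l_\chi$ be the weight decomposition under $\mathfrak a$. The subspace $\sum_{\chi\ne0}(\mathfrak l_\chi+[\mathfrak l_\chi,\mathfrak l_{-\chi}])$ is an ideal. It contains $d\iota(\mathfrak g)$, because $\mathfrak g$ is generated by its root spaces. So by (N),
$$\mathfrak l_0=\sum_{\chi\ne0}[\mathfrak l_\chi,\mathfrak l_{-\chi}]. \tag{3.8}$$
In particular $L$ is perfect, hence unimodular, and Theorem 3.1 applies.

For $a\in\mathfrak a$, put
$$\mathfrak u(a)=\bigoplus_{\chi(a)<0}\mathfrak l_\chi,\qquad\mathfrak z(a)=\bigoplus_{\chi(a)=0}\mathfrak l_\chi,\qquad U(a)=\exp\mathfrak u(a).$$
The set $U(a)$ is a group, since $\mathfrak u(a)$ is nilpotent. Call $a$ *regular* if $\mathfrak z(a)=\mathfrak l_0$, and *admissible* if all its components in the $\mathfrak a_i$ are nonzero. Since $\dim\mathfrak a_i\ge2$, the admissible elements form a connected set that meets every hyperplane.

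Let $\mathcal N=L^0(X,\Lambda)$. Let $\mathcal G$ be the Polish group of pairs $(\phi,\ell)\in\mathcal N\times L$, composed as the transformations $(x,y)\mapsto(\ell x,\phi(x)y)$ of $X\times\Lambda$. We call $(\phi,\ell)$ a *lift* of $\ell$. The metric $\|\cdot\|_2$ on $\mathcal N$ is bi-invariant and is invariant under conjugation by $\mathcal G$.

The cocycle $c$ is the same thing as the continuous homomorphism $g\mapsto\tilde g=(c(g,\cdot),\iota(g))$. We must extend this to a continuous homomorphism $L\to\mathcal G$ consisting of lifts. For $a\in\mathfrak a$, write $\tilde a$ for the image of $\exp a$.

Let $\mathcal Z$ be the centralizer of $\tilde G$ in $\mathcal N$, let $\mathcal G'$ be the centralizer of $\mathcal Z$ in $\mathcal G$, and let $\mathcal T=\mathcal Z\cap\mathcal G'$. Then $\tilde G\subset\mathcal G'$, and $\mathcal T$ is a closed central subgroup of $\mathcal G'$. Lemmas 3.4–3.6 construct the extension modulo $\mathcal T$.

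**3.4. Lemma.** 1° *Each $u\in U(a)$ has a unique lift $s_a(u)$ such that $\tilde a^ns_a(u)\tilde a^{-n}\to e$. The map $s_a$ is a homomorphism into $\mathcal G'$, and $s_a(e^v)\to e$ as $v\to0$ in $\mathfrak u(a)$.*

2° *If a lift $t\in\mathcal G'$ of $\ell$ commutes with $\tilde a$ modulo $\mathcal T$, then $ts_a(u)t^{-1}=s_a(\ell u\ell^{-1})$. Moreover, $s_a=s_b$ on $\exp(\mathfrak u(a)\cap\mathfrak u(b))$.*

3° *If $a$ is admissible, two lifts in $\mathcal G'$ of the same element that commute with $\tilde a$ modulo $\mathcal T$ are equal modulo $\mathcal T$.*

*Proof.* 1°. Write $g=\exp a$. The $\mathcal N$-coordinate of $\tilde a^n(\phi,u)\tilde a^{-n}$ is at distance
$$\|\phi-c(g^n,u\,\cdot)^{-1}c(g^n,\cdot)\|_2$$
from $1$. So existence, uniqueness and continuity at the identity follow from Theorem 3.1. Uniqueness shows that $s_a$ is multiplicative and that its values commute with $\mathcal Z$.

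2°. Since $\mathcal T$ is central in $\mathcal G'$,
$$\tilde a^n\,ts_a(u)t^{-1}\,\tilde a^{-n}=t\,\tilde a^ns_a(u)\tilde a^{-n}\,t^{-1}\to e.$$
This proves the first assertion. Apply it with $t=\tilde b^n$. If $u\in\exp(\mathfrak u(a)\cap\mathfrak u(b))$, we see that $\tilde b^ns_a(u)\tilde b^{-n}\to e$. Hence $s_a(u)=s_b(u)$.

3°. This is Mautner's argument. The quotient of the two lifts is an element $f\in\mathcal N\cap\mathcal G'$ with $\tilde a^nf\tilde a^{-n}=fz_n$, where $z_n\in\mathcal T$. Suppose that $g_n=\exp(na)\,g\exp(-na)$ tends to $e$ as $n\to+\infty$ or as $n\to-\infty$. Then
$$\|\tilde gf\tilde g^{-1}-f\|_2=\|\tilde g_nfz_n\tilde g_n^{-1}-fz_n\|_2=\|\tilde g_nf\tilde g_n^{-1}-f\|_2\to0.$$
Such elements $g$ generate $G$, because $a$ is admissible. Hence $f\in\mathcal Z\cap\mathcal G'=\mathcal T$. $\square$

In the next two lemmas we work in $\mathcal G'/\mathcal T$. A *section* over a subalgebra $\mathfrak h\subset\mathfrak l$ assigns a lift of $e^v$ to each small $v\in\mathfrak h$, in such a way that the lift tends to $e$ as $v\to0$. Sections that agree near the identity are identified. We use repeatedly that if $\mathfrak h$ is a direct sum of three subalgebras, then elements of $\exp\mathfrak h$ near $e$ factor uniquely and smoothly into three small factors.

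**3.5. Lemma.** *There is a section $s_0$ over $\mathfrak l_0$ whose values commute with $\tilde b$ for all $b\in\mathfrak a$.*

*Proof.* Let $\chi\ne0$, $v\in\mathfrak l_\chi$ and $w\in\mathfrak l_{-\chi}$. Choose an admissible $a\in\ker\chi$ and a regular $b$ with $\chi(b)>0$. By 3.4.2°, the element
$$W(t)=s_{-b}(e^v)\,s_b(e^{tw})\,s_{-b}(e^v)^{-1}$$
commutes with $\tilde a$. It lifts $\exp(t\,e^{\mathrm{ad}\,v}w)$. The vector $e^{\mathrm{ad}\,v}w$ lies in $\mathfrak z(a)$, and its component in $\mathfrak l_0$ is $[v,w]$. For small $t$, factor
$$\exp(t\,e^{\mathrm{ad}\,v}w)=u_-(t)\,z(t)\,u_+(t),$$
with $u_\pm(t)\in\exp(\mathfrak z(a)\cap\mathfrak u(\pm b))$ and $z(t)\in\exp\mathfrak l_0$. Then $z'(0)=[v,w]$. The element
$$Z(t)=s_{-b}(u_-(t))^{-1}\,W(t)\,s_b(u_+(t))^{-1}$$
is a lift of $z(t)$ that commutes with $\tilde a$ and tends to $e$ as $t\to0$. For any $b'\in\mathfrak a$, the conjugate of $Z(t)$ by $\tilde b'$ is another lift of $z(t)$ commuting with $\tilde a$. By 3.4.3° it equals $Z(t)$.

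By (3.8), we can choose such curves $z_1,\dots,z_k$ whose derivatives at $0$ form a basis of $\mathfrak l_0$. The products $z_1(t_1)\cdots z_k(t_k)$ are then local coordinates on $\exp\mathfrak l_0$. Define $s_0$ by the products $Z_1(t_1)\cdots Z_k(t_k)$. $\square$

**3.6. Lemma.** *There is a continuous homomorphism $\sigma:L\to\mathcal G'/\mathcal T$, consisting of lifts, such that $\sigma(\iota(g))=\tilde g\mathcal T$ for all $g\in G$.*

*Proof.* Fix a regular $b$. For admissible $a$, define a section over $\mathfrak z(a)$ by
$$\eta_a(u_-zu_+)=s_{-b}(u_-)\,s_0(z)\,s_b(u_+),$$
where $u_\pm\in\exp(\mathfrak z(a)\cap\mathfrak u(\pm b))$ and $z\in\exp\mathfrak l_0$. Its values commute with $\tilde a'$ whenever $\mathfrak z(a)\subset\mathfrak z(a')$. By 3.4.3°, they are the only lifts commuting with $\tilde a$, so $\eta_a$ is multiplicative near $e$. Now define a section over $\mathfrak l$ by
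$$\sigma_a(u_-zu_+)=s_{-a}(u_-)\,\eta_a(z)\,s_a(u_+),\qquad u_\pm\in U(\pm a),\ z\in\exp\mathfrak z(a).$$
By 3.4.1° and 3.4.2°, near the identity we have
$$\sigma_a(\ell\ell')=\sigma_a(\ell)\sigma_a(\ell')\quad\text{if }\ell'\in U(a)\text{ or }\ell'\in\exp\mathfrak z(a). \tag{3.9}$$

We claim that $\sigma_a$ is locally constant in $a$. Let $a'$ be admissible and so close to $a$ that $\chi(a')$ has the sign of $\chi(a)$ whenever $\chi(a)\ne0$. Then $\mathfrak z(a')\subset\mathfrak z(a)$ and
$$\mathfrak u(\pm a')=\mathfrak u(\pm a)\oplus(\mathfrak u(\pm a')\cap\mathfrak z(a)).$$
Factor $\ell=u_-zu_+$ with respect to $a$. Then factor $z=v_-z'v_+$, inside $\exp\mathfrak z(a)$, with respect to $a'$. By 3.4.2°,
$$\sigma_{a'}(\ell)=s_{-a}(u_-)\,\big[s_{-a'}(v_-)\,\eta_{a'}(z')\,s_{a'}(v_+)\big]\,s_a(u_+).$$
The bracket is a lift of $z$ commuting with $\tilde a$, so it equals $\eta_a(z)$. This proves the claim.

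The admissible set is connected, so all the $\sigma_a$ are one section $\sigma$. Applying (3.9) to both $a$ and $-a$ shows that $\sigma$ is a local homomorphism. It is continuous at $e$, and $L$ is simply connected, so it extends to a continuous homomorphism on $L$, which again consists of lifts.

Finally, let $g$ be a small element of a root subgroup of $G$, and choose an admissible $a$ that contracts it. Then $\tilde g=s_a(\iota(g))$ by 3.4.1°, so $\sigma(\iota(g))=\tilde g\mathcal T$. Such elements generate $G$. $\square$

It remains to remove $\mathcal T$. Choose Borel representatives $t_\ell\in\mathcal G'$ of $\sigma(\ell)$. They satisfy $t_\ell t_{\ell'}=\Omega(\ell,\ell')t_{\ell\ell'}$ for a Borel 2-cocycle $\Omega$ with values in $\mathcal T$. The group $\mathcal T$ generates an abelian von Neumann subalgebra $L^\infty(Y)\subset M$, so it is a closed subgroup of $L^0(Y,\mathbb T)$.

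By (H) and Bargmann's theorem ([B]), every Borel 2-cocycle $L\times L\to\mathbb T$ is a coboundary. By Moore's theorem ([M, IV, Theorems 1 and 2]), a Borel cocycle with values in $L^0(Y,\mathbb T)$ is a direct integral of scalar cocycles, and is a coboundary if almost all of these are. Hence
$$\Omega(\ell,\ell')=f(\ell)f(\ell')f(\ell\ell')^{-1}$$
for a Borel map $f:L\to L^0(Y,\mathbb T)$. Modulo $\mathcal T$, the map $f$ is a homomorphism from a perfect group to an abelian group. So $f$ takes values in $\mathcal T$.

Thus $\hat\sigma(\ell)=f(\ell)^{-1}t_\ell$ is a Borel homomorphism $L\to\mathcal G'$, hence a continuous one. The map $g\mapsto\hat\sigma(\iota(g))\tilde g^{-1}$ is a homomorphism $G\to\mathcal T$, and it is trivial because $G$ is perfect. So $\hat\sigma$ is the required extension.

Any extension agrees with $s_a$ on $U(a)$, by 3.4.1°. The groups $U(a)$ generate $L$ by (3.8), which proves uniqueness. $\square$

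**3.7. Remarks.** 1°. Under (N) the algebra $\mathfrak l$ is perfect. Its universal central extension $\mathfrak l^\sharp$ satisfies (H), and the unique lift of $d\iota$ to $\mathfrak l^\sharp$ satisfies (N). So, after replacing $G$ by its universal cover, every cocycle extends to the simply connected group $L^\sharp$ with Lie algebra $\mathfrak l^\sharp$.

2°. Condition (H) cannot be dropped. Let $G$ be the universal cover of $Sp_{2n}(\mathbb R)$, $n\ge2$, and let $L=G\ltimes\mathbb R^{2n}$. Let $L'$ be the semidirect product of $G$ with the Heisenberg group. Take a lattice $\Delta'\subset L'$ that meets the Heisenberg group in a lattice, and let $\Delta$ be its image in $L$. The circle bundle $L'/\Delta'\to L/\Delta$ defines a scalar $L'$-cocycle that is nontrivial on the center of the Heisenberg group. The uniqueness statement did not use (H), so the restriction of this cocycle to $G$ does not extend to $L$.

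3°. If $\Lambda$ is countable and $G$ acts ergodically, (H) is unnecessary. Indeed, for $f\in\mathcal Z$ the set $\{f=e\}$ is $G$-invariant, so $\mathcal T$ is discrete. Then $\sigma$ lifts to $\mathcal G'$ because $L$ is simply connected.

## 4. Applications

We use the following standard consequence of Fubini's theorem (see [Z, §4.2] and [PV, §3]). If a closed normal subgroup $H_0$ of $H$ acts freely and properly on an $H$-space $Y$, then pull-back identifies the cohomology classes of cocycles for $H/H_0\curvearrowright Y/H_0$ with those for $H\curvearrowright Y$.

For a lattice $\Delta\subset L$ and a Borel section $j:L/\Delta\to L$, let $\omega(\ell,x)=j(\ell x)^{-1}\ell\,j(x)\in\Delta$ be the canonical cocycle.

**4.1. Theorem.** *Let $G$ and $L$ be as in Theorem 3.3, and let $\Delta\subset L$ be a lattice. Every cocycle of $G\curvearrowright L/\Delta$ into a group $\Lambda$ of finite type is cohomologous to $\rho\circ\omega$, for some homomorphism $\rho:\Delta\to\Lambda$. If $\iota$ is a closed embedding, then $\Delta\curvearrowright G\backslash L$ is $\mathcal U_{\rm fin}$-cocycle superrigid.*

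*Proof.* By Theorem 3.3, the cocycle extends to $L\curvearrowright L/\Delta$. Apply the principle above to $L\times\Delta\curvearrowright L$, first with $H_0=\Delta$ and then with $H_0=L$. It shows that every cocycle of $L\curvearrowright L/\Delta$ is cohomologous to one of the form $\rho\circ\omega$.

Equivalently, every cocycle of $G\times\Delta\curvearrowright L$ is cohomologous to a homomorphism of $\Delta$. Taking $H_0=G$ gives the last assertion. $\square$

**4.2. Corollary.** *Let $G$, $L$ and $\Delta$ be as in Theorem 4.1, with $G$ simply connected, and let $\Gamma\subset G$ be a lattice. The left-right action $\Gamma\times\Delta\curvearrowright L$ is $\mathcal U_{\rm fin}$-cocycle superrigid. Equivalently, every cocycle of $\Gamma\curvearrowright L/\Delta$ into a group $\Lambda$ of finite type is cohomologous to*
$$(g,x)\mapsto\rho(g,\omega(g,x))$$
*for a homomorphism $\rho:\Gamma\times\Delta\to\Lambda$. This applies in particular when $L$ is simple and $\iota$ is nontrivial.*

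*Proof.* Embed $G$ in $G\times L$ as the graph of $\iota$. The ideal it generates contains $[\mathfrak g,\mathfrak g]\oplus0$, and therefore also $0\oplus\mathfrak l$. So (N) holds. Condition (H) holds by the Künneth formula and Whitehead's lemmas.

Now apply Theorem 4.1 to the lattice $\Gamma\times\Delta$. The quotient of $G\times L$ by the graph is $L$, with the left-right action. If $L$ is simple and $\iota$ is nontrivial, then (N) is clear and (H) is Whitehead's second lemma. $\square$

**4.3. Corollary.** *Let $G$ have higher rank, and let $G\to SL_n(\mathbb R)$ be a representation with no nonzero invariant vector and no nonzero invariant alternating form. Let $\Gamma\subset G$ be a lattice preserving $\mathbb Z^n$. Then $\Gamma\ltimes\mathbb Z^n\curvearrowright\mathbb R^n$ is $\mathcal U_{\rm fin}$-cocycle superrigid. Thus every cocycle of $\Gamma\curvearrowright\mathbb T^n$ into a group of finite type comes from a homomorphism of $\Gamma\ltimes\mathbb Z^n$. This applies to $SL_n(\mathbb Z)$ for all $n\ge3$.*

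*Proof.* We may replace $G$ by its universal cover and $\Gamma$ by its preimage. Indeed, a pulled-back cocycle is trivial on the kernel, which acts trivially, so any homomorphism cohomologous to it is trivial on the kernel as well.

Put $L=G\ltimes\mathbb R^n$ and $\Delta=\Gamma\ltimes\mathbb Z^n$. The absence of invariant vectors gives (N). By the Hochschild–Serre theorem, $H^2(\mathfrak l,\mathbb R)$ is the space of invariant alternating forms on $\mathbb R^n$, so (H) holds. The quotient of $L$ by $G$ is $\mathbb R^n$ with the affine action of $\Delta$, and Theorem 4.1 applies. $\square$

## References

[B] V. Bargmann: *On unitary ray representations of continuous groups*, Ann. of Math. **59** (1954), 1–46.

[BHV] B. Bekka, P. de la Harpe, A. Valette: "Kazhdan's property (T)", Cambridge University Press, 2008.

[DK] D. Damjanović, A. Katok: *Periodic cycle functionals and cocycle rigidity for certain partially hyperbolic $\mathbb R^k$ actions*, Discrete Contin. Dyn. Syst. **13** (2005), 985–1005.

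[DV] D. Drimbe, S. Vaes: *Superrigidity for dense subgroups of Lie groups and their actions on homogeneous spaces*, arXiv:2107.06159.

[FM] D. Fisher, G. Margulis: *Almost isometric actions, property (T), and local rigidity*, Invent. Math. **162** (2005), 19–80.

[F1] A. Furman: *Orbit equivalence rigidity*, Ann. of Math. **150** (1999), 1083–1108.

[F2] A. Furman: *On Popa's cocycle superrigidity theorem*, Int. Math. Res. Not. (2007), arXiv:math/0608364.

[GIT] D. Gaboriau, A. Ioana, R. Tucker-Drob: *Cocycle superrigidity for translation actions of product groups*, arXiv:1603.07616.

[I] A. Ioana: *Cocycle superrigidity for profinite actions of property (T) groups*, Duke Math. J. **157** (2011), 337–367.

[KS] A. Katok, R. Spatzier: *First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity*, Publ. Math. IHÉS **79** (1994), 131–156.

[M] C. C. Moore: *Group extensions and cohomology for locally compact groups, III and IV*, Trans. Amer. Math. Soc. **221** (1976), 1–33 and 35–58.

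[Pe] D. Petz: *Quasi-entropies for states of a von Neumann algebra*, Publ. RIMS **21** (1985), 787–800.

[Po] S. Popa: *Cocycle and orbit equivalence superrigidity for malleable actions of w-rigid groups*, Invent. Math. **170** (2007), 243–295.

[PS] S. Popa, R. Sasyk: *On the cohomology of Bernoulli actions*, Ergodic Theory Dynam. Systems **27** (2007), 241–251.

[PV] S. Popa, S. Vaes: *Cocycle and orbit superrigidity for lattices in $SL(n,\mathbb R)$ acting on homogeneous spaces*, in "Geometry, rigidity, and group actions", University of Chicago Press, 2011, 419–451.

[U] A. Uhlmann: *Relative entropy and the Wigner–Yanase–Dyson–Lieb concavity in an interpolation theory*, Comm. Math. Phys. **54** (1977), 21–32.

[VW] K. Vinhage, Z. J. Wang: *Local rigidity of higher rank homogeneous abelian actions: a complete solution via the geometric method*, arXiv:1510.00848.

[WZ] D. Witte Morris, R. Zimmer: *Ergodic actions of semisimple Lie groups on compact principal bundles*, Geom. Dedicata **106** (2004), 11–27.

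[Z] R. Zimmer: "Ergodic theory and semisimple groups", Birkhäuser, 1984.
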